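\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sph}{\mathbb S^d}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Equal-weight cubature formulas for arbitrary spectra]
{Equal-weight cubature formulas for arbitrary spectra\\ on spheres and compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cubature formulas, designs, Marcinkiewicz-Zygmund inequalities, homogeneous spaces, matrix discrepancy.}

\begin{abstract}
Let $X$ be a closed connected Riemannian manifold of dimension $d\ge2$, and let $L$ be an arbitrary finite set of nonnegative integers. We prove that for every
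$$N\ge C_X\sum_{k\in L}(1+k)^{d-1}$$
there is a cubature formula with $N$ nodes and equal weights which is exact for all Laplace eigenfunctions with frequencies in $\bigcup_{k\in L}[k,k+1)$. The nodes also satisfy an $L^2$ Marcinkiewicz-Zygmund inequality on each dyadic part of this spectrum. In particular, every rotation invariant space $V$ of spherical polynomials has a design with $O_d(\dim V)$ points. For the space of all polynomials of a given degree, this is the theorem of Bondarenko, Radchenko and Viazovska. We also obtain the linear bound conjectured by Kane, with a constant depending on the manifold, for all invariant function spaces on symmetric spaces of compact type and on flag manifolds.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed connected Riemannian manifold of dimension $d$, with normalized volume $\sigma$, geodesic balls $B(x,a)$ and nonnegative Laplacian $\Delta$. The main example is the unit sphere $\sph$. All functions are real, and $\|f\|$ is the norm in $L^2(\sigma)$. The \emph{frequency} of an eigenfunction is the square root of its eigenvalue. A \emph{spectral space} is a nonzero space $V$ spanned by finitely many nonconstant eigenfunctions. We write $V=\bigoplus_{l\ge0}V_l$, where $V_0$ carries the frequencies in $(0,2)$ and $V_l$, $l\ge1$, those in $[2^l,2^{l+1})$. The components of $f\in V$ are denoted by $f_l$, and $f_{\le l}$, $V_{\le l}$, etc., have the obvious meaning. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$.

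This paper concerns the following problem.

\medskip
{\bf Question:} {\it Given an arbitrary spectral space $V$, how many nodes $x_1,\dots,x_N\in X$ are needed in order that
\begin{equation}\label{cub}
\int_Xf\,d\sigma=\frac1N\sum_{j=1}^Nf(x_j)\qquad\text{for all }f\in V\,?
\end{equation}
Is a constant multiple of $\dim V$ enough?}
\medskip

A list of nodes, not necessarily distinct, which satisfies \eqref{cub} is called a \emph{design} for $V$. Our starting point is the work [DW] of Dai and Wang. They constructed positive cubature formulas and Marcinkiewicz-Zygmund (MZ) inequalities on spherical caps with two features: the number of nodes is comparable to the dimension, and the size of each weight is known. We ask for the same two features when the spectrum is arbitrary and the weights are exactly equal.

Let us review what is known. With unrestricted positive weights, $\dim V+1$ nodes suffice by Carath\'eodory's theorem. Designs of some size always exist [SZ]. When $V$ contains \emph{all} frequencies up to $n$, positive formulas with $O(n^d)$ scattered nodes on $\sph$ go back to [MNW]. The existence of designs of this size, conjectured by Korevaar and Meyers, was proved by Bondarenko, Radchenko and Viazovska [BRV]. It was extended to algebraic manifolds in [EMO] and to Riemannian manifolds in [GG]. Designs for other sets of degrees on the sphere appear in [DS, BOT], under the name of designs of a given (harmonic) index. For an invariant space $V$ on a connected homogeneous space, Kane [K] proved that $O((\dim V)^2)$ nodes suffice, and conjectured the bound $O(\dim V)$.

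The arguments of [MNW, DW, BRV, GG] use a partition into cells so small that the functions in $V$ oscillate little on a typical cell. If $n$ is the highest frequency, this takes about $n^d$ nodes, however small $V$ may be. We proceed differently. Each node starts as a smooth probability measure, whose support is halved again and again while \eqref{cub} is kept exact. Half of the measures are localized at a time, and the error is removed by slightly changing the densities of the other half. This is possible as long as no single measure is indispensable for controlling the gradients of the functions in $V$. The main difficulty is to keep that property through an unbounded number of scales with no loss. For this we use the recent balancing theorem of Guo, Fang and Lu [GFL] and the method of Akbas and Sra [AS1, AS2].

Our main theorem applies to every spectral space whose elements cannot stay near their largest possible size over many wavelengths.

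\begin{thm}\label{main}
Let $0<\gamma\le1$, let $V$ be a spectral space, and let $m_l\ge0$ be numbers such that
\begin{equation}\label{hyp}
2^{rd}\int_{B(x,2^{-r})}f^2\,d\sigma\le m_l\,2^{-\gamma(l-r)}\|f\|^2,\qquad f\in V_l,\ x\in X,\ 0\le r\le l.
\end{equation}
Then for every integer $N\ge C\sum_lm_l$ there is a design $x_1,\dots,x_N$ for $V$ such that
\begin{equation}\label{mz}
\frac12\|f\|^2\le\frac1N\sum_{j=1}^Nf(x_j)^2\le\frac32\|f\|^2,\qquad f\in V_l,\ l\ge0.
\end{equation}
The constant $C$ depends only on $X$ and $\gamma$.
\end{thm}

In each of the next three corollaries, \eqref{hyp} holds with no assumption on the set of frequencies, and the design also satisfies \eqref{mz}.

\begin{cor}\label{windows}
Let $d\ge2$ and let $L$ be a nonempty finite set of nonnegative integers. For every $N\ge C_X\sum_{k\in L}(1+k)^{d-1}$ there are $N$ nodes such that \eqref{cub} holds for all eigenfunctions with frequencies in $\bigcup_{k\in L}[k,k+1)$.
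\end{cor}

\begin{cor}\label{sphere}
Let $d\ge2$, and let $V$ be the span of the spherical harmonics on $\sph$ whose degrees lie in an arbitrary nonempty finite set of positive integers. Then $V$ has a design of every size $N\ge C_d\dim V$.
\end{cor}

\begin{cor}\label{hom}
Let $X=G/K$, where $G$ is a compact connected Lie group and the Lie algebras satisfy
\begin{equation}\label{iso}
\mathfrak g=\mathfrak k+[\mathfrak k,\mathfrak g].
\end{equation}
Then every nonzero finite-dimensional $G$-invariant space $V\subset C(X)$ has a design of every size $N\ge C_{G,K}\dim V$.
\end{cor}

Condition \eqref{iso} says that the identity component of $K$ fixes no nonzero tangent vector. It holds whenever $K$ has the same rank as $G$, and hence for flag manifolds. It also holds for all symmetric spaces of compact type, among them projective spaces, Grassmannians of dimension at least two, and compact semisimple groups with the two-sided action. It is preserved under products.

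{\it Remark 1.5.} For $L=\{0,\dots,n\}$, Corollary \ref{windows} is the theorem of [BRV, GG], and the order $n^d$ is best possible [DGS, GG]. For a sparse spectrum the gain can be a full power of $n$. Take, for instance, $q$ arbitrary degrees between $n/2$ and $n$ on $\mathbb S^2$. Then [BRV] gives $O(n^2)$ nodes and [K] gives $O(q^2n^2)$, while Corollary \ref{sphere} gives $O(qn)$. Our constants do not depend on the number of dyadic blocks, even when many blocks have the same dimension.

{\it Remark 1.6.} Corollary \ref{hom} gives the order predicted in [K, Section 5.2], but it is not the whole conjecture. Kane considers all connected homogeneous spaces, and his bound is meant to be uniform over them. Our constant depends on the space, and \eqref{iso} excludes tori. See Section 5.

Section 2 contains two lemmas on balancing matrices. In Section 3 we describe the construction and deduce the main results from one inductive step, Lemma \ref{step}. That lemma is proved in Section 4, and Section 5 discusses the limits of the method.

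\section{Two balancing lemmas}

For a finite family $(A_j)$ of real matrices of the same size, put
$$s^2=\max\Bigl\{\Bigl\|\sum_jA_jA_j^T\Bigr\|,\Bigl\|\sum_jA_j^TA_j\Bigr\|\Bigr\},\qquad
v=\max_{|c|=1}\Bigl\|\sum_jc_jA_j\Bigr\|_F,$$
where $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm. We need to balance finitely many families $(A^b_j)_j$ at once, under the assumption
\begin{equation}\label{small}
\sum_b(1+v_b)^4s_b^2\le c_0,
\end{equation}
where $s_b,v_b$ are the parameters of the $b$-th family and $c_0>0$ is a small absolute constant.

We use the following consequence of [GFL, Corollary 2.3], which is [AS2, Proposition 3.2].

\medskip
{\it Let $\Omega\subset\R^n$ be open, convex and symmetric about $0$. Let $P\in W^{1,1}(\R^n)$ be a probability density which vanishes outside $\Omega$ and satisfies $\int\nabla P\,\nabla P^T/P\le M$ for a positive definite matrix $M$. If finitely many vectors $a_j$ satisfy $a_j^TMa_j<1/9$, then $\sum_j\xi_ja_j\in\Omega$ for some signs $\xi_j$.}
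\medskip

The first lemma is a variant of the variance-Frobenius criterion of [AS2], and its proof follows the method of [AS1, AS2]. The difference is that $v_b$ may be large, provided that $s_b$ is correspondingly small.

\begin{lem}\label{signs}
If the matrices $A_j^b$, $1\le j\le n$, are symmetric and \eqref{small} holds, then there are signs $\xi_j$ such that $\|\sum_j\xi_jA^b_j\|\le5$ for all $b$.
\end{lem}

\begin{proof}
Let $H_b(x)=\sum_jx_jA_j^b$ and $\Omega=\{x:\|H_b(x)\|<1\text{ for all }b\}$. On $\Omega$ define
$$U_b=-\log\det(I-H_b^2)-\tr H_b^2,\qquad U=\tfrac12|x|^2+\sum_b(4+16v_b^2)U_b .$$
Let $P$ be the probability density proportional to $e^{-U}$ on $\Omega$ and zero elsewhere, and let $\E$ be its expectation. The determinants occur in $P$ with exponents at least $4$. Thus $P\in C^2(\R^n)$, and integration by parts gives $\int\nabla P\nabla P^T/P=\E\nabla^2U$. We shall prove that
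\begin{equation}\label{hess}
\E\nabla^2U_b\le260\,s_b^2v_b^2\,I.
\end{equation}
Then $\E\nabla^2U\le2I$ for small $c_0$, and the criterion above, applied to the coordinate vectors divided by $5$, proves the lemma.

Fix $b$ and drop it from $A_j,H,s,v$. Put $Z=(I-H)^{-1}$, $Z_-=(I+H)^{-1}$ and $E_j=Z^{1/2}A_jZ^{1/2}-A_j$. For $A=\sum c_jA_j$,
\begin{equation}\label{conv}
\nabla^2U_b(c,c)=\tr(ZAZA)+\tr(Z_-AZ_-A)-2\tr A^2\ge\Bigl\|\sum_jc_jE_j\Bigr\|_F^2.
\end{equation}
To see the inequality, diagonalize $H$. For two eigenvalues $h,h'$ and $z=(1-h)^{-1}(1-h')^{-1}$ we have $(1+h)^{-1}(1+h')^{-1}\ge1/z$ and $z+1/z-2\ge(\sqrt z-1)^2$. In particular, every $U_b$ is convex.

Let $\Gamma=Z\otimes Z$. We claim that every vector-valued polynomial $F$ satisfies
\begin{equation}\label{poin}
\min_y\E\la\Gamma(F-y),F-y\ra\le2\sum_j\E\la\Gamma\partial_jF,\partial_jF\ra .
\end{equation}
This is a matrix Brascamp-Lieb inequality in the sense of [CE]; we include the argument. Put $J=e^{-U}\Gamma$ and $\mathcal L=J^{-1}\sum_j\partial_jJ\partial_j$. Consider $\mathcal L$ with the Neumann condition on the smooth bounded convex domain $\{U<R\}$. Two integrations by parts give
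\begin{equation}\label{boch}
\int\la J\mathcal LF,\mathcal LF\ra\ge-\sum_{j,k}\int\la J\,\partial_k(J^{-1}\partial_jJ)\,\partial_jF,\partial_kF\ra
\end{equation}
for smooth $F$ satisfying the boundary condition. Here we have dropped the square of the Hessian of $F$ and a boundary term, which is nonnegative by convexity. With $w_j=J^{1/2}\partial_jF$, the integrand on the right, including its sign, is
$$\sum_{j,k}\partial_j\partial_kU\,\la w_j,w_k\ra-Q_1-Q_2,$$
where $Q_i=\sum_{j,k}\la(A_k+E_k)w_j,(A_j+E_j)w_k\ra$, the matrices acting on the $i$-th tensor factor.

Write $|w|^2=\sum|w_j|^2$ and $\Lambda=\sum_{j,k}\partial_j\partial_kU_b\la w_j,w_k\ra$. For any two families $(B_j)$, $(B_j')$, the sum $\sum_{j,k}\la B_kw_j,B'_jw_k\ra$ is the inner product of the tensors $\sum_jB_j\otimes w_j$ and $\sum_jB'_j\otimes w_j$ with two indices interchanged. The tensor for $(A_j)$ has norm at most $v|w|$, and by \eqref{conv} that for $(E_j)$ has norm at most $\Lambda^{1/2}$. Also $\sum_{j,k}\la A_kw_j,A_jw_k\ra\le s^2|w|^2$. Hence
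$$Q_i\le s^2|w|^2+2v|w|\Lambda^{1/2}+\Lambda\le\tfrac14|w|^2+(1+8v^2)\Lambda .$$
By the choice of $U$, the integrand in \eqref{boch} is at least $|w|^2/2$. So the nonzero Neumann eigenvalues of $-\mathcal L$ are at least $1/2$. Letting $R\to\infty$ gives \eqref{poin}.

Now let $u$ be a unit eigenvector of $\E\Gamma$ for its largest eigenvalue $\lambda$, and take $F=\Gamma^{-1}u$. We have $\E H=0$ by symmetry, and $\E H^2\le s^2I$ by the scalar Brascamp-Lieb inequality. Therefore the left side of \eqref{poin} is
$$\E\la\Gamma^{-1}u,u\ra-\lambda^{-1}\ge1-s^2-\lambda^{-1}.$$
Since $-\partial_jF=(A_j\otimes Z^{-1}+Z^{-1}\otimes A_j)u$ and $Z^{-1}\le4Z$, the right side is at most $32s^2\lambda$. For small $c_0$ this rules out $\lambda=2$. The same holds when all matrices are multiplied by $t\in[0,1]$, the coefficients $4+16v_b^2$ being kept fixed. As $\lambda$ is continuous in $t$ and equals $1$ at $t=0$, we get $\lambda<2$, and then $\lambda\le1+130s^2$. Finally, $\E\tr(ZAZA)\le\lambda\|A\|_F^2$, and $Z_-$ has the same distribution as $Z$. So the identity in \eqref{conv} gives \eqref{hess}.
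\end{proof}

The second lemma follows by the dyadic rounding of [LSV]. The constant $c_0$ may be smaller here.

\begin{lem}\label{choice}
For each $j$ in a finite set let $(p_{je})_e$ be a finite probability vector. Suppose that families $(A^b_{je})_{j,e}$ of rectangular matrices satisfy \eqref{small}, and that $\sum_ep_{je}A^b_{je}=0$ for all $j,b$. Then there are indices $e(j)$ such that $\|\sum_jA^b_{j,e(j)}\|\le1$ for all $b$.
\end{lem}

\begin{proof}
Replacing $A$ by $\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$, we may assume symmetry. It suffices to round arbitrary dyadic probability vectors to vectors with entries $0,1$ so that each $\sum_{j,e}p_{je}A^b_{je}$ changes by at most $1$; the lemma then follows by approximation. Suppose all $p_{je}$ are multiples of $2^{-k}$, $k\ge1$. For each $j$, an even number of them are odd multiples, and we group these in pairs. The differences of the matrices in the pairs have parameters at most $\sqrt2s_b$ and $\sqrt2v_b$. Apply Lemma \ref{signs} to five times these differences, and move mass $2^{-k}$ within each pair according to its sign. All $p_{je}$ become multiples of $2^{1-k}$, and each sum changes by at most $2^{-k}$. Now iterate.
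\end{proof}

\section{Proofs of the main results}

Assume \eqref{hyp}, with $\sum_lm_l<\infty$. In the proof of Theorem \ref{main}, implicit constants depend only on $X$ and $\gamma$. Put
$$\beta=\gamma/30,\qquad\mu_l=\frac1N\sum_k2^{-\beta|k-l|}m_k,\qquad\ve=C_*^2\sum_l\mu_l .$$
Thus $m_l/N\le\mu_l\le2^{\beta|l-k|}\mu_k$ and $\ve\lesssim C_*^2N^{-1}\sum_lm_l$. We shall choose, in this order, small constants $\eta,\kappa$, a large constant $C_*$, a small constant $\delta$, and a bound for $\ve$. The implicit constants do not depend on these choices.

\subsection*{Local averages}
Define
$$W_rf(x)=\int_X2^{rd}(1+2^r\dist(x,y))^{-d-1}f(y)^2\,d\sigma(y).$$
This function varies by a bounded factor on any ball of radius $O(2^{-r})$. For $s\ge r$, the average of $W_sf$ over such a ball is $\lesssim W_rf$ at its center. Also $\int W_rf\,d\sigma\le C_0\|f\|^2$ for a constant $C_0$. The standard kernel estimates for smooth spectral multipliers (see [GM]) give, for fixed $k,n\ge0$,
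\begin{equation}\label{loc}
|\nabla^k\Delta^{-n}f(x)|^2\lesssim4^{(k-2n)l}\,W_lf(x),\qquad f\in V_l.
\end{equation}
Summing \eqref{hyp} over dyadic balls, we get
\begin{equation}\label{dec}
W_rf(x)\lesssim m_l2^{-\gamma(l-r)}\|f\|^2,\qquad f\in V_l,\ r\le l.
\end{equation}
By \eqref{loc} and \eqref{dec}, the squares of an orthonormal basis of $V_l$ add up to $O(m_l)$ everywhere. So each quadratic form $f\mapsto W_rf(x)$ has trace $O(m_l)$ on $V_l$, and $\dim V_l\lesssim m_l$.

We also fix finitely many smooth vector fields $Y_i$ with $|\nabla f|^2=\sum_i(Y_if)^2$, and write $Df=(Y_if)_i$.

\subsection*{Cells and bumps}
Fix an odd integer $p>d/2+1$. Let $\psi\in C^p(\R^d)$ be the tensor product cardinal B-spline of order $p+2$. It is a probability density supported on $I=[0,p+2]^d$ and positive inside $I$, and
\begin{equation}\label{ref}
\psi(u)=\sum_{e\in\{0,\dots,p+2\}^d}c_e2^d\psi(2u-e),\qquad c_e>0,\quad\sum_ec_e=1.
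\end{equation}
Fix a finite atlas of parametrizations $\varphi$ and a subordinate smooth partition of unity. A \emph{cell} of level $r$ is a map $\Phi(u)=\varphi(z+2^{-r}u)$, where $z$ lies in a fixed compact neighborhood of the corresponding support. We also call $Q=\Phi(I)$ a cell. Only large $r$ will occur. The \emph{children} of $\Phi$ are the cells $u\mapsto\Phi((u+e)/2)$, with $e$ as in \eqref{ref}.

A \emph{bump} on $\Phi$ is a probability measure $\nu=\Phi_*(\psi q\,du)$, $q\in H^p(I)$, such that
$$R(\nu):=\|\nabla q\|_{L^\infty(I)}+\|\nabla^pq\|_{L^2(I)}\le2\eta .$$
Then $|q-1|\lesssim\eta$. Take $\eta$ so small that $1/2\le q\le2$, and so that multiplying \eqref{ref} by $q$ and normalizing gives a convex combination
\begin{equation}\label{split}
\nu=\sum_ep_e\nu_e,\qquad R(\nu_e)\le\tfrac23R(\nu),
\end{equation}
of bumps on the children. This is possible because rescaling multiplies both terms of $R$ by at most $1/2$, and normalizing multiplies them by $1+O(\eta)$.

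\subsection*{Admissible systems}
Let $\nu_1,\dots,\nu_N$ be bumps on cells $\Phi_j$ of level $r$, and put $Q_j=\Phi_j(I)$ and $y_j=\Phi_j(0)$. Define
$$S(g,f)=\frac1N\sum_j\int Dg\cdot Df\,d\nu_j,\qquad\|f\|_S^2=S(f,f),\qquad
|f|_*=\sum_l2^{-|l-r|/4}\|\nabla f_l\|,$$
and let $\tau(n)=\sum_{i\in\mathbb Z,\,i<n}2^{-\beta|i|}$, so that $\tau(r-l)\lesssim2^{-\beta(l-r)_+}$. We call the system \emph{admissible} if $R(\nu_j)\le\eta$ for all $j$, if
\begin{equation}\label{exact}
\sum_j\int f\,d\nu_j=0,\qquad f\in V,
\end{equation}
and if the following three conditions hold.

\smallskip
{\bf (A)} For $f\in V_l$,
\begin{align*}
\frac1N\sum_j\int W_sf\,d\nu_j&\le(C_0+2^{-\beta(l-r)})\|f\|^2&&\text{if }r\le s\le l,\\
\frac1N\sum_j\sup_{Q_j}W_lf&\le C_1\|f\|^2&&\text{if }l\le r.
\end{align*}
Here $C_1$ is $C_0+1$ times a bound for the factor by which $W_lf$ varies on a cell of level at least $l$.

{\bf (B)} For $f\in V_l$ and $g\in V_{\le l}$,
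$$\Bigl|S(g,f)-\int\nabla g\cdot\nabla f\,d\sigma\Bigr|\le\kappa\,\tau(r-l)\,\|g\|_S\|\nabla f\| .$$

{\bf (C)} For each of the functionals $a(f)=N^{-1/2}Y_if(y_j)$, the function $u=u_a\in V_{\le r}$ defined by $S(u,f)=a(f)$, $f\in V_{\le r}$, satisfies
$$\|u\|_S^2\le C_*^2\sum_{l\le r}\mu_l,\qquad|u|_*\le C_*\sqrt{\mu_r},$$
$$|S(u,f)|\le2^{-\beta(l-r)}\sqrt{\mu_r}\,\|\nabla f\|\qquad(f\in V_l,\ l>r).$$

For small $\kappa$, condition (B) makes $S$ positive definite on $V$; see Lemma \ref{local}. It does not make $S$ uniformly comparable to $\|\nabla f\|^2$. What replaces such a comparison is (C), which says that every single measure makes a small contribution to $S$.

\begin{lem}\label{start}
If $C_*$ is large, then there are $r_0$ and $N_0$, depending only on $X$ and $\eta$, such that for every $N\ge N_0$ there is an admissible system of level $r_0$ with $N^{-1}\sum_j\nu_j=\sigma$.
\end{lem}

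\begin{proof}
In each chart consider the cells of level $r$ with $z\in2^{-r}\mathbb Z^d$. Give such a cell $c$ the weight $t_c=2^{-rd}\vartheta(\varphi(z))$, where $\vartheta$ is the member of the partition of unity for that chart. Discard the cells of weight zero. Let $\psi_c\sigma=\Phi_*(\psi\,du)$ and $\Psi=\sum_ct_c\psi_c$. Derivatives of a B-spline series are B-spline series in the differences of the coefficients. So, as $r\to\infty$, $\Psi$ stays bounded in $C^p$ and bounded away from zero. The probability measure $\nu_c$ proportional to $(\psi_c/\Psi)\sigma$ therefore has $R(\nu_c)\lesssim2^{-r}$. Fix $r=r_0$ so that this is below $\eta/2$. We have
$$\sigma=\sum_c\pi_c\nu_c,\qquad\pi_c=\int t_c\psi_c/\Psi\,d\sigma .$$
The vector $(\pi_c)$ is the gradient, at $s_c=\log t_c$, of the convex function $\int\log(\sum_ce^{s_c}\psi_c)\,d\sigma$. Since $X$ is connected, its Hessian vanishes only on constant vectors. By the inverse function theorem, a small change of the $t_c$ makes all $N\pi_c$ integers when $N$ is large, and keeps $R(\nu_c)\le\eta$. Repeat each $\nu_c$ exactly $N\pi_c$ times.

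Now $S(g,f)=\int\nabla g\cdot\nabla f\,d\sigma$, so \eqref{exact}, (A) and (B) hold. By \eqref{loc} and \eqref{dec}, $\|\nabla u_l\|\lesssim\sqrt{\mu_l}$, which gives (C).
\end{proof}

The next lemma is the heart of the paper. Its proof is postponed to Section 4.

\begin{lem}\label{step}
The constants $\kappa$, $C_*$ and $\ve_0>0$ can be chosen, depending only on $X$ and $\gamma$, so that the following holds if $\ve\le\ve_0$. For every admissible system $(\nu_j)$ of level $r\ge r_0$ there is an admissible system $(\nu'_j)$ of level $r+1$ with $Q'_j\subset Q_j$ and
\begin{equation}\label{mzstep}
\Bigl|\frac1N\sum_j\int f^2\,d(\nu_j'-\nu_j)\Bigr|\le\frac\beta8\,2^{-2\beta|l-r|}\|f\|^2,\qquad f\in V_l .
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\sum m_l\gtrsim\dim V\ge1$, a large $C$ ensures that $N\ge N_0$ and $\ve\le\ve_0$. Start from Lemma \ref{start} and iterate Lemma \ref{step}. For each $j$ the cells shrink to a point $x_j$, and \eqref{exact} becomes \eqref{cub} in the limit. Summing \eqref{mzstep} over $r$ gives \eqref{mz}.
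\end{proof}

\begin{proof}[Proofs of Corollaries \ref{windows} and \ref{sphere}]
Choose a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-1,1]$ and with $\widehat\phi$ supported in a small interval about $0$. By H\"ormander's parametrix (see [So, Chapters 4 and 5]), the kernel of $\phi(k-\sqrt\Delta)$ is
$$O\bigl((1+k)^{d-1}(1+k\dist(x,y))^{-(d-1)/2}\bigr).$$
Let $V$ be the span of the nonconstant eigenfunctions in question, and let $n_l$ be the number of windows $[k,k+1)$, $k\in L$, in the $l$-th dyadic block. The sum of the corresponding $n_l$ operators dominates the orthogonal projection onto $V_l$. Schur's test on $B(x,2^{-r})$ gives \eqref{hyp} with $\gamma=1/2$ and $m_l=Cn_l2^{l(d-1)}$. This proves Corollary \ref{windows}. Corollary \ref{sphere} follows, because the harmonics of degree $k\ge1$ have a single frequency, comparable to $k$, and form a space of dimension $\sim k^{d-1}$.
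\end{proof}

\begin{proof}[Proof of Corollary \ref{hom}]
Give $X$ the metric induced by a bi-invariant metric on $G$, and remove the constants from $V$. The Laplacian is then the Casimir operator, so $V$ is a spectral space and every $V_l$ is an orthogonal representation of $G$. We verify \eqref{hyp} with $\gamma=1/4$ and $m_l=C\dim V_l$.

Let $\lambda=2^l$ and $\lambda^{-1}\le a\le1$. Let $v\in V_l$ represent evaluation at the base point. Then $f(gK)=\la f,gv\ra$, $\|v\|^2=\dim V_l$, and $Zv=0$ for $Z\in\mathfrak k$. Each fixed element of $\mathfrak g$ acts on $V_l$ as a skew operator of norm $O(\lambda)$. Fix $Y\in\mathfrak g$ and $Z\in\mathfrak k$, and put $Y'=[Y,Z]$ and $w=Y'v$. For $|t|\le1$ we have $\Ad(e^{tY})Z=Z+tY'+O(t^2)$, and therefore
$$\la e^{tY}Zw,v\ra=-\la e^{tY}w,(\Ad(e^{tY})Z)v\ra=-t\la e^{tY}w,w\ra+O(t^2\lambda^2\|v\|^2).$$
Since $Zw=[Z,Y']v$ has norm $O(\lambda\|v\|)$, it follows that
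$$|\la e^{tY}w,w\ra|\lesssim\lambda^2\|v\|^2\bigl((1+\lambda|t|)^{-1}+|t|\bigr).$$
Let $b=(a/\lambda)^{1/2}\le a$. Bounding the norm of the Gram operator of $(e^{tY}w)_{0\le t\le b}$ by its Hilbert-Schmidt norm, we obtain
$$\frac1b\int_0^b\la f,e^{tY}w\ra^2dt\lesssim\lambda^2(a\lambda)^{-1/4}\|v\|^2\|f\|^2,\qquad f\in V_l.$$
Apply this to $g^{-1}f$ and average over $g$. The same bound follows for the average of $\la f,gY'v\ra^2$ over any ball in $G$ of radius comparable to $a$. By \eqref{iso}, this extends to every fixed $Y'\in\mathfrak g$. Finally, for an orthonormal basis $(T_i)$ of $\mathfrak g$,
$$\la f,gv\ra=\sum_i\la(\Ad(g)T_i)\Delta^{-1}f,\,gT_iv\ra .$$
Expand $\Ad(g)T_i$ in this basis and use $\|T_k\Delta^{-1}f\|\lesssim\lambda^{-1}\|f\|$. The average of $f^2$ over a ball of radius $a$ is then $O((a\lambda)^{-1/4}\dim V_l)\|f\|^2$, as required.
\end{proof}

\section{Proof of Lemma \ref{step}}

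Throughout this section $S$, $\Phi_j$, $Q_j$, $y_j$ and $u_a$ refer to the given admissible system of level $r$. We use the following Euclidean norms and seminorms, where $m\le r$ and $s\in\mathbb Z$:
\begin{align*}
\|f\|_{(s)}^2&=\|f_{\le r}\|_S^2+\sum_{l>r}4^{s(l-r)}\|\nabla f_l\|^2,&&f\in V,\\
\omega_j(f)^2&=N^{-1}4^l\,W_{\min(l,r)}f(y_j),&&f\in V_l,\\
\alpha_{j,m}(f)^2&=N^{-1}|Df(y_j)|^2+\sum_{l\le m}2^{l-m}\omega_j(f_l)^2,&&f\in V_{\le m},\\
[f]_{j,s}^2&=\alpha_{j,r}(f_{\le r})^2+\sum_{l>r}4^{s(l-r)}\omega_j(f_l)^2,&&f\in V.
\end{align*}
We also write $\la F\ra_j^2=N^{-1}2^{rd}\int_{Q_j}|F|^2d\sigma$. By \eqref{loc}, for fixed $i\ge0$,
\begin{equation}\label{bern}
\begin{aligned}
2^l\la f\ra_j+2^{-li}\la\nabla^iDf\ra_j&\lesssim\omega_j(f),&&f\in V_l,\\
N^{-1/2}2^{-mi}\sup_{Q_j}|\nabla^iDf|&\lesssim\alpha_{j,m}(f),&&f\in V_{\le m}.
\end{aligned}
\end{equation}
Let $\mathcal H_j$ be the Hilbert space of signed measures $\theta=(\Phi_j)_*(\rho\,du)$, where $\rho\in H^p(\R^d)$ is supported in $I$ and has integral zero. Its norm is $\|\theta\|=\|\rho\|_{H^p}\gtrsim\|\rho\|_{C^1}$.

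\begin{lem}\label{local}
For small $\kappa$ the following statements hold.

{\rm(i)} If $k\le l$ and $f\in V_{\le l}$, then $\|f_{\le k}\|_S+\|\nabla f_k\|\lesssim2^{(l-k)/8}\|f\|_S$. Moreover $|f|_*\lesssim\|f\|_S\sim\|f\|_{(0)}$ on $V$.

{\rm(ii)} On their respective domains,
$$\sum_j\omega_j(f)^2\lesssim\|\nabla f\|^2,\qquad\sum_j\alpha_{j,m}(f)^2\lesssim\|f\|_S^2,\qquad\sum_j[f]^2_{j,s}\lesssim\|f\|_{(s)}^2.$$
Relative to the norms on the right, the individual forms $\omega_j^2$, $\alpha_{j,m}^2$ and $[\,\cdot\,]_{j,s}^2$ have traces $O(\mu_l)$, $O(\ve)$ and $O(\ve)$.

{\rm(iii)} For $f\in V$, $0\le s\le p+1$ and $\theta\in\mathcal H_j$,
$$\sum_{i\le s}2^{-ri}\la\nabla^iDf\ra_j\lesssim[f]_{j,s},\qquad
\Bigl|\int f\,d\theta\Bigr|\lesssim N^{1/2}2^{-r}\|\theta\|\,[f]_{j,-p-1}.$$
\end{lem}

\begin{proof}
(i) By (B), $\|f_{\le l}\|_S^2$ lies between the two numbers
$$(1\pm3\kappa\tau(r-l))\bigl(\|f_{<l}\|_S^2+\|\nabla f_l\|^2\bigr).$$
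Take $\kappa$ so small that the lower factor is at least $2^{-1/4}$, and iterate. For the comparison with $\|f\|_{(0)}$ use $\sum_{l>r}\tau(r-l)\lesssim1$. The bound for $|f|_*$ follows from these two facts.

(ii) The assertions on $\omega_j$ follow from (A) and the trace bound after \eqref{dec}. By (i), the second term of $\alpha_{j,m}^2$ has the required sum and trace. That term also dominates $N^{-1}|Df-Df(y_j)|^2$ on $Q_j$, so the first terms add up to $O(\|f\|_S^2)$. The trace of the first term is $O(\ve)$ because $\|u_a\|_S^2\le\ve$. The assertions on $[\,\cdot\,]_{j,s}$ follow.

(iii) For $f_{\le r}$, use \eqref{bern} and the fact that $\theta$ has mass zero. For $f_{>r}$, let $\zeta$ be a fixed smooth cutoff equal to $1$ on $I$, and put $F_l=\zeta\cdot(f_l\circ\Phi_j)$, $l>r$. For every fixed integer $t$,
$$\|F_l\|_{H^t}\lesssim N^{1/2}2^{-r}2^{(t-1)(l-r)}\omega_j(f_l).$$
For $t\ge0$ this follows from \eqref{loc}. For $t=-2n$, write $f_l=\Delta^n(\Delta^{-n}f_l)$ and use \eqref{loc} again; the other cases follow by interpolation. Since $|\la F_k,F_l\ra_{H^t}|\le\|F_k\|_{H^{t+1}}\|F_l\|_{H^{t-1}}$, the inner products gain a factor $2^{-|k-l|}$. Hence
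$$\Bigl\|\sum_{l>r}F_l\Bigr\|_{H^t}^2\lesssim N4^{-r}\sum_{l>r}4^{(t-1)(l-r)}\omega_j(f_l)^2.$$
Now take $t=s+1$ and $t=-p$.
\end{proof}

The next two lemmas will each be used twice, in the following situation. The indices are divided into sets $A$ and $B$. For $j\in A$, $\tilde\nu_j$ is a bump on $\Phi_j$. For $i\in B$, $\tilde\nu_i$ is a bump on a cell $\tilde\Phi_i$, which is either $\Phi_i$ or one of its children. We assume that
\begin{equation}\label{half}
\frac1N\sum_{i\in B}\int|Df|^2d\tilde\nu_i\ge\frac14\|f\|_S^2,\qquad f\in V.
\end{equation}
The first of the two lemmas shows that the measures in $B$ can cancel any change made in $A$.

\begin{lem}\label{absorb}
There is a linear map $(\theta_j)_{j\in A}\mapsto(\theta_i)_{i\in B}$ from $\bigoplus_A\mathcal H_j$ to $\bigoplus_B\mathcal H_i$, of norm $O(1)$, such that $\sum_{j=1}^N\int f\,d\theta_j=0$ for all $f\in V$. Each of its components has Hilbert-Schmidt norm $O(\sqrt\ve)$. Moreover $\theta_i=(\tilde\Phi_i)_*(\psi q_i\,du)$ with $\|q_i\|_{H^p}\lesssim\|\theta_i\|$.
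\end{lem}

\begin{proof}
Choose a smooth $\chi\ge0$, compactly supported in the interior of $I$, with $\psi\le\chi+t$. Define $\chi_i$ by $\chi_i\sigma=(\tilde\Phi_i)_*(\chi\,du)$, and put
$$S_\chi(g,f)=\frac1N\sum_{i\in B}\int\chi_i\,\nabla g\cdot\nabla f\,d\sigma .$$
By \eqref{half} and Lemma \ref{local}, $\|f\|_S^2\le8S_\chi(f,f)+Ct\|f\|_S^2$. We fix $t$ so small that $S_\chi(f,f)\gtrsim\|f\|_{(0)}^2$. Let $g\in V$ be the solution of
$$NS_\chi(g,f)=-\sum_{j\in A}\int f\,d\theta_j\qquad(f\in V),$$
and put $\theta_i=-\operatorname{div}(\chi_i\nabla g)\,\sigma$. The cancellation holds by construction. The assertion on $q_i$ holds because $\psi$ is bounded below on the support of $\chi$.

Let $k=p+1$, an even number, and $E=N^{-1/2}2^{-r}(\sum_A\|\theta_j\|^2)^{1/2}$. By Lemma \ref{local},
$$|S_\chi(g,f)|\lesssim E\|f\|_{(-k)},\qquad\|\theta_i\|\lesssim N^{1/2}2^r[g]_{i,k}.$$
In view of Lemma \ref{local}(ii), both norm bounds will follow from $\|g\|_{(k)}\lesssim E$.

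Taking $f=g$ gives $\|g\|_{(0)}\lesssim E$. Let $T=(4^{-r}\Delta)^{k/2}$, which preserves each $V_l$. By Lemma \ref{local}(i),
$$\|g\|_{(k)}\lesssim\|g\|_{(0)}+\|Tg\|_{(0)},\qquad\|T^2g\|_{(-k)}\lesssim\|g\|_{(k)}.$$
Let $T$ act on $1$-forms through the Hodge Laplacian, so that it commutes with the exterior derivative. Then $\int\chi_i\la dg,dT^2g\ra\,d\sigma=\int\la T(\chi_i\,dg),dTg\ra\,d\sigma$. The form $T(\chi_i\,dg)-\chi_i\,dTg$ is supported in $Q_i$ and bounded by $C2^{rd}\sum_{s<k}2^{-rs}|\nabla^sDg|$. Consequently
$$\|Tg\|_{(0)}^2\lesssim S_\chi(Tg,Tg)\lesssim|S_\chi(g,T^2g)|+\sum_i[g]_{i,k-1}[g]_{i,k}
\lesssim\bigl(E+\|g\|_{(k-1)}\bigr)\|g\|_{(k)}.$$
Since $\|g\|_{(k-1)}\le\|g\|_{(0)}^{1/k}\|g\|_{(k)}^{1-1/k}$, we conclude that $\|g\|_{(k)}\lesssim E$.
\end{proof}

For a family $\theta=(\theta_j)_{j=1}^N$ with $\theta_j\in\mathcal H_j$, and for $u=u_a$ as in (C), put
$$h(g,f)=\frac1N\sum_j\int Dg\cdot Df\,d\theta_j,\qquad T_a(f)=\sum_lh(u_{<l},f_l).$$

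\begin{lem}\label{balance}
Let $0<\delta<1$, and let $\ve$ be small in terms of $\delta$. For each $j\in A$ we can choose one of the bumps $\tilde\nu_{j,e}$ in \eqref{split} so that the following holds. If $\theta_j=\tilde\nu_{j,e}-\tilde\nu_j$ for $j\in A$, and $(\theta_i)_{i\in B}$ is given by Lemma \ref{absorb}, then
\begin{enumerate}
\item[(a)] $|h(g,f)|\le\delta2^{-|l-r|/2}\|g\|_S\|\nabla f\|$ for $g\in V_{\le\min(l,r)}$ and $f\in V_l$;
\item[(b)] $|h(g,f)|\le\delta2^{-2\beta(l-r)}\|\nabla g\|\|\nabla f\|$ for $g\in V_k$, $f\in V_l$ and $r<k\le l$;
\item[(c)] $|N^{-1}\sum_j\int F\,d\theta_j|\le\delta2^{-2\beta|l-r|}\|f\|^2$ for $f\in V_l$, where $F=f^2$, or $F=W_sf$ with $r<s\le l$;
\item[(d)] $|T_a(f)|\le\delta\sqrt{\mu_r}\,|f|_*$ for all $a$ and all $f\in V$;
\item[(e)] $\|\theta_i\|\le\delta$ for $i\in B$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\iota=(j,e)$, let $\theta^\iota$ be the family obtained by changing only $\tilde\nu_j$ to $\tilde\nu_{j,e}$ within $A$ and then applying Lemma \ref{absorb}. By \eqref{split}, $\sum_ep_{je}\theta^{(j,e)}=0$. Each quantity in (a)--(e) is linear in $\theta$, and each bound is a bound on the norm of a matrix. So it suffices to check \eqref{small} for these matrices, divided by the required bounds, and to apply Lemma \ref{choice}.

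The map $c\mapsto\sum c_\iota\theta^\iota$ is bounded from $\ell^2$ to $\bigoplus\mathcal H_j$. Hence, for linear maps $L_j$ from $\mathcal H_j$ to a common Euclidean space,
\begin{equation}\label{bessel}
\sum_\iota\Bigl|\sum_jL_j\theta^\iota_j\Bigr|^2\lesssim\sum_j\|L_j\|_{HS}^2.
\end{equation}
We write $h_j$ for the $j$-th term of $h$, and $h^\iota$ for the form associated with $\theta^\iota$.

(a) Let $m=\min(l,r)$. We claim that
\begin{equation}\label{prod}
|h_j(g,f)|\lesssim2^{-|l-r|}\|\theta_j\|\,\alpha_{j,m}(g)\,\omega_j(f).
\end{equation}
For $l\le r$, use that $\theta_j$ has mass zero, and bound the oscillation of $Dg\cdot Df$ on $Q_j$ by \eqref{loc} and \eqref{bern}. For $l>r$, integrate by parts once to remove the derivative from $f$, and use \eqref{bern}. By \eqref{bessel} and \eqref{prod},
$$\sum_\iota h^\iota(g,f)^2\lesssim4^{-|l-r|}\sum_j\alpha_{j,m}(g)^2\omega_j(f)^2.$$
Sum this over an orthonormal basis in either variable and use Lemma \ref{local}(ii). This gives $s^2\lesssim4^{-|l-r|}\ve$ and, more precisely,
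\begin{equation}\label{var}
\sum_\iota\|h^\iota(g,\cdot)\|_{V_l^*}^2\lesssim4^{-|l-r|}\mu_l\|g\|_S^2,
\end{equation}
where $V_l$ carries the norm $\|\nabla f\|$. For arbitrary $\theta$, \eqref{prod} also gives
$$\sup_{\|g\|_S=1}h(g,f)^2\lesssim4^{-|l-r|}\sum_j\|\theta_j\|^2\omega_j(f)^2.$$
Summing over a basis of $V_l$, we obtain
\begin{equation}\label{frob}
v^2\lesssim4^{-|l-r|}\mu_l.
\end{equation}

(b) Integration by parts gives $|h_j(g,f)|\lesssim2^{k-l}\|\theta_j\|\omega_j(g)\omega_j(f)$. As in (a), it follows that $s^2+v^2\lesssim4^{k-l}\ve$. There is a second bound for $s$, and this is where the decay in \eqref{hyp} enters. If $\theta_j$ has density $\rho$ in the coordinates $\Phi_j$, then \eqref{bern} and \eqref{dec} give
$$\|h_j(g,\cdot)\|_{V_l^*}^2\lesssim\mu_l2^{-\gamma(l-r)}\la\rho\,Dg\ra_j^2.$$
Point evaluations are uniformly bounded on $H^p$, so $\sum\rho^2\lesssim1$ when $\rho$ runs through an orthonormal basis of $\mathcal H_j$. Apply \eqref{bessel}, and do the same with $f$ and $g$ interchanged. This gives $s^2\lesssim2^{-\gamma(k-r)}\ve$. The two bounds together yield
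\begin{equation}\label{future}
s^2\lesssim2^{-\gamma|l-r|/2}\ve,\qquad v^2\lesssim\ve.
\end{equation}

(c) In both cases the average of $N^{-1}4^lF$ over $Q_j$ is $O(\omega_j(f)^2)$. For $l>r$, the argument of (b) with $k=l$ therefore gives \eqref{future}. For $l\le r$ only $F=f^2$ occurs, and the oscillation argument of (a) gives \eqref{future}.

(d) Regard $T_a$ as a vector with squared norm $\sum_l2^{|l-r|/2}\|T_a\|_{V_l^*}^2$. Then $|T_a(f)|$ is at most this norm times $|f|_*$. Form the block diagonal matrix whose blocks are these column vectors. By \eqref{var}, Lemma \ref{local}(i) and $\|u_a\|_S^2\le\ve$,
$$s^2\lesssim\ve\sum_l2^{3|l-r|/4}4^{-|l-r|}\mu_l\lesssim\ve\mu_r.$$
For $g\in V_{\le r}$ we have $\sum_aS(u_a,g)^2=\sum_aa(g)^2\lesssim\|g\|_S^2$. So $\sum_a\ell(u_a)^2\lesssim\|\ell\|^2$ for every linear functional $\ell$ on $(V_{\le r},\|\cdot\|_S)$. Apply this to $\ell(g)=h(g_{<l},f)$, sum over a basis of $V_l$, and use \eqref{frob}. The same series appears, and we get $v^2\lesssim\mu_r$.

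(e) For the block diagonal matrix with blocks $\theta_i$, $i\in B$, Lemma \ref{absorb} gives $s^2\lesssim\ve$ and $v\lesssim1$.

Now divide each matrix by its required bound. For each $l$ there are $O(1+|l-r|)$ families of types (a)--(c), and there is one family of each of the types (d) and (e). Since $\gamma/2=15\beta$, the sum in \eqref{small} is
$$\lesssim\delta^{-6}\ve\Bigl(1+\sum_l(1+|l-r|)\,2^{(12\beta-\gamma/2)|l-r|}\Bigr)\lesssim\delta^{-6}\ve.$$
This is at most $c_0$ when $\ve$ is small.
\end{proof}

We record two consequences of (a), (b) and Lemma \ref{local}(i). For $g\in V_{\le l}$ and $f\in V_l$,
\begin{equation}\label{hb}
|h(g,f)|\lesssim\delta2^{-\beta|l-r|}\|g\|_S\|\nabla f\|,\qquad
|h(g,g)|\lesssim\delta2^{-\beta(r-l)_+}\|g\|_S^2.
\end{equation}
For the second one, write $h(g,g)=\sum_{k\le l}h(g_{<k}+g_{\le k},g_k)$, and use (a) for $k\le r$.

\begin{proof}[Proof of Lemma \ref{step}]
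{\it The construction.} Let $S_j$ be the $j$-th term of $S$. By Lemma \ref{local}, $|S_j(g,f)|\lesssim[g]_{j,0}[f]_{j,0}$. As in (a) above, the family $(S_j)$ has $s^2+v^2\lesssim\ve$ relative to $\|\cdot\|_S$. Apply Lemma \ref{choice} with the two options $\pm3S_j$. It divides the indices into sets $A_1,A_2$ such that $\sum_{A_1}S_j\ge S/3$ and $\sum_{A_2}S_j\ge S/3$.

Apply Lemma \ref{balance} with $(A,B)=(A_1,A_2)$, and add $\theta_j$ to $\nu_j$ for every $j$. By (e), the densities in $A_2$ change by a factor $1+O(\delta)$, and by \eqref{hb} the whole form $S$ changes by $O(\delta)S$. So, for small $\delta$, the new measures are bumps, and those in $A_1$ satisfy \eqref{half}. Apply Lemma \ref{balance} again, with $(A,B)=(A_2,A_1)$, and call the resulting measures $\nu_j'$.

Each $\nu_j'$ is a bump on a child of $\Phi_j$, with $R(\nu_j')\le\frac23\eta+C\delta\le\eta$, and \eqref{exact} is preserved. From now on $\theta_j=\nu_j'-\nu_j$, and primes refer to the new system. Thus $h=S'-S$, and (a)--(d) hold with $2\delta$ in place of $\delta$.

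{\it Conditions {\rm(A)} and {\rm(B)}.} For small $\delta$, (c) gives \eqref{mzstep} and the first line of (A). The second line of (A) follows from the first when $l=r+1$, and from $Q_j'\subset Q_j$ when $l\le r$. By \eqref{hb}, the inequality in (B) holds for $S'$ with the constant
$$\bigl(\kappa\tau(r-l)+C\delta2^{-\beta|l-r|}\bigr)\bigl(1+C\delta2^{-\beta(r-l)_+}\bigr)
\le\kappa\tau(r-l)+C'\delta2^{-\beta|l-r|}.$$
This is at most $\kappa\tau(r+1-l)$ if $C'\delta\le\kappa$.

{\it Condition {\rm(C)}.} Let $a$ and $a'$ be corresponding functionals of the two systems. Let $u$ and $u'$ be their representatives, and put $w=u'-u$. By \eqref{loc} and \eqref{dec},
\begin{equation}\label{aa}
|a'(f)|\lesssim\sqrt{\mu_l}\,\|\nabla f\|,\qquad|(a'-a)(f)|\lesssim2^{l-r}\sqrt{\mu_l}\,\|\nabla f\|,\qquad f\in V_l.
\end{equation}
For $f\in V_{\le r+1}$ we have
$$S'(w,f)=(a'-a)(f_{\le r})+a'(f_{r+1})-S(u,f_{r+1})-h(u,f).$$
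By \eqref{aa}, Lemma \ref{local}(i) and the third inequality of (C), the first three terms are $O(\sqrt{\mu_r})\|f\|_S$. For the last term, (a) and (d) give
$$|h(u,f)|\le|T_a(f)|+\sum_{l\le r}|h(f_{\le l},u_l)|\lesssim\delta\bigl(\sqrt{\mu_r}+|u|_*\bigr)\|f\|_S.$$
Assume that $\delta C_*\le1$, and take $f=w$. Since $S'\sim S$, we obtain
\begin{equation}\label{w}
\|w\|_{S'}\lesssim\sqrt{\mu_r},
\end{equation}
with a constant independent of $\kappa$ and $C_*$. We now check the three inequalities of (C), using $\sqrt{\mu_r}\le2^{\beta/2}\sqrt{\mu_{r+1}}$.

For the first, expanding $S'(w,w)$ gives
$$\|u'\|_{S'}^2=\|u\|_S^2+2(a'-a)(u)-h(u,u)+\|w\|_{S'}^2.$$
By \eqref{aa}, $|(a'-a)(u)|\lesssim\sqrt{\mu_r}\,|u|_*\le C_*\mu_r$. By (a) and (d),
$$|h(u,u)|=\Bigl|2T_a(u)+\sum_lh(u_l,u_l)\Bigr|\lesssim\delta\sqrt{\mu_r}\,|u|_*+\delta|u|_*^2\lesssim C_*\mu_r.$$
So the squared norm grows by $O(C_*\mu_r)$, which is at most $C_*^2\mu_{r+1}$ if $C_*$ is large.

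For the second, note that $u\in V_{\le r}$. By Lemma \ref{local}(i) and \eqref{w}, the norm $|u'|_*$, taken at level $r+1$, is at most
$$2^{-1/4}C_*\sqrt{\mu_r}+C\sqrt{\mu_r}\le C_*\sqrt{\mu_{r+1}}$$
if $C_*$ is large.

For the third, let $f\in V_l$ with $l>r+1$. Then $S'(u',f)=S(u,f)+T_a(f)+S'(w,f)$. By (C), (d), \eqref{w} and condition (B) for $S'$,
$$|S'(u',f)|\le(1+2\delta+C\kappa)\,2^{-\beta(l-r)}\sqrt{\mu_r}\,\|\nabla f\|.$$
This is the required bound once $1+2\delta+C\kappa\le2^{\beta/2}$.

All the requirements are met by choosing $\kappa$, then $C_*$, then $\delta$, and finally $\ve_0$.
\end{proof}

\section{Concluding remarks}

\subsection{The decay hypothesis}
The factor $2^{-\gamma(l-r)}$ in \eqref{hyp} is used only to obtain \eqref{future}. It makes the effects of all coarser scales on a block $V_l$ summable. On the circle, the function $\cos nx$ has no such decay, and \eqref{hyp} forces $m_l\gtrsim2^{\gamma l}$ even when $\dim V_l=2$. For this reason our proof does not give Kane's bound on tori, or for one-sided invariant spaces on a group. The dependence of the constant on $X$ comes from the charts, the kernel estimates and the Sobolev embedding, and we have not tried to estimate it.

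\subsection{The MZ inequality}
The same nodes satisfy \eqref{mz} on all blocks $V_l$ simultaneously. Taking $\delta$ smaller replaces $1/2$ and $3/2$ by any two constants on either side of $1$, at the cost of a larger $C$. We do not claim \eqref{mz} on the whole space $V$. The proof avoids it: it needs only the first inequality of (C), whose bound grows by $O(\mu_r)$ at level $r$, and these increments add up to $O(N^{-1}\sum_lm_l)$.

\end{document}
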